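\documentclass[11pt]{article}

\usepackage[top=1in, bottom=1.25in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qn}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Partitioning the edges of the hypercube into copies of a graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H$ be a subgraph of a hypercube. We show that three necessary divisibility conditions decide, for all large $n$, whether the edges of $Q_n$ can be partitioned into copies of $H$. This is the analogue of Wilson's theorem for the hypercube, and it determines exactly which graphs satisfy a conjecture of Gruslys, Leader and Tan. We prove the corresponding result for faces of any fixed dimension.
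\end{abstract}

\section{Introduction} \label{sec:introduction}

The \emph{hypercube} $Q_n$ is the graph on $\{0,1\}^n$ in which two vertices are adjacent if they differ in exactly one coordinate. That coordinate is the \emph{direction} of the edge. A \emph{copy} of a graph $H$ is a subgraph isomorphic to $H$, and $H$ \emph{decomposes} a graph $G$ if the edges of $G$ can be partitioned into copies of $H$. Throughout, $H$ has at least one edge.

Wilson~\cite{Wilson1976} proved that a fixed graph decomposes every large complete graph that satisfies the natural divisibility conditions. Is there such a theorem for the hypercube? If $H$ decomposes $Q_n$, then $H$ is a subgraph of a hypercube, its number of edges $e(H)$ divides $n2^{n-1}$, and the greatest common divisor of its degrees, $\gcd(H)$, divides $n$. The last two conditions can always be met by a choice of $n$, which suggests the following conjecture (see~\cite{Gruslys}).

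\begin{conj}[Gruslys, Leader and Tan] \label{conj:main}
Every subgraph of a hypercube with at least one edge decomposes $Q_n$ for some $n$.
\end{conj}

Offner~\cite{Offner} had proved an approximate version, conjectured by Stout, in which a proportion $o(1)$ of the edges may be left uncovered. Exact decompositions are known for special classes of graphs. Fink~\cite{Fink} and, independently, Stout showed that every tree with $n$ edges decomposes $Q_n$, and Horak, \v{S}ir\'a\v{n} and Wallis~\cite{HSW} extended this to graphs whose blocks are edges or even cycles. For a fixed tree, all large admissible $n$ are covered by the proof of the Bar\'at--Thomassen conjecture~\cite{BHLMT}. Paths and cycles, whose length may grow with $n$, were studied by Erde~\cite{Erde}, by Anick and Ramras~\cite{AR} and by Axenovich, Offner and Tompkins~\cite{AOT}; the last paper also surveys the search for an analogue of Wilson's theorem. Much less is known about denser graphs. For instance, Gruslys~\cite{Gruslys} singled out $Q_k$ with one edge deleted as an open case.

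Bonamy, Morrison and Scott~\cite{BMS} disproved Conjecture~\ref{conj:main} by finding a third obstruction. Consider the number of edges that a copy of $H$ has in a given direction, and let $\dir(H)$ be the greatest common divisor of these numbers, over all directions and all copies of $H$ in all hypercubes. Since $Q_n$ has $2^{n-1}$ edges in each direction, $H$ can decompose it only if $\dir(H)$ is a power of $2$ (we count $1$ as a power of every prime). They constructed graphs for which this fails.

Our main result is that there are no further obstructions.

\begin{thm} \label{thm:main}
Let $H$ be a subgraph of a hypercube, and let $n$ be sufficiently large in terms of $H$. Then $H$ decomposes $Q_n$ if and only if
$$
 e(H) \mid n2^{n-1}, \qquad \gcd(H) \mid n \qquad\text{and}\qquad \dir(H) \mid 2^{n-1}.
$$
\end{thm}

Thus Conjecture~\ref{conj:main} holds for $H$ precisely when $\dir(H)$ is a power of $2$. If $H$ is $Q_k$ with one edge deleted, where $k \ge 2$, then $\gcd(H) = \dir(H) = 1$, so $H$ decomposes a large $Q_n$ exactly when $k2^{k-1}-1$ divides $n$.

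The proof works for faces of any dimension. For a finite set $V$ we write $Q_V = \FF_2^V$, so that $Q_n = Q_{[n]}$, where $[n] = \{1, \dotsc, n\}$. A \emph{face of type} $I \subset V$ is a coset of the coordinate subspace $\FF_2^I$; it is an \emph{$r$-face} if $|I| = r$. An \emph{embedding} of $Q_U$ into $Q_V$ is a map $x \mapsto y + \sum_{j \in U} x_j e_{\pi(j)}$, where $y \in Q_V$, the map $\pi : U \to V$ is injective and the $e_i$ are the standard basis vectors.

Let $k \ge r \ge 1$ and let $\HH$ be a non-empty family of non-empty sets of $r$-faces of $Q_k$. From now on, a \emph{block} in $Q_V$ is the image of a member of $\HH$ under an embedding of $Q_k$ into $Q_V$. For $0 \le s \le r$ we define
\begin{align*}
 g_s &= \gcd \big\{ |\{\sigma \in H : \sigma \supset \sigma_0\}| \,:\, H \in \HH,\ \sigma_0 \text{ an $s$-face of } Q_k \big\}, \\
 h_s &= \gcd \big\{ |\{\sigma \in H : \text{the type of $\sigma$ contains } J\}| \,:\, H \in \HH,\ J \subset [k],\ |J| = s \big\}.
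\end{align*}

\begin{thm} \label{thm:faces}
Let $n$ be sufficiently large in terms of $\HH$. Then the $r$-faces of $Q_n$ can be partitioned into blocks if and only if, for every $0 \le s \le r$,
\begin{equation} \label{eq:div}
 g_s \,\Big|\, \binom{n-s}{r-s} \qquad\text{and}\qquad h_s \,\Big|\, 2^{n-r}\binom{n-s}{r-s}.
\end{equation}
\end{thm}

For $r = 0$ and a single set $H$, the analogous statement is the theorem of Gruslys~\cite{Gruslys} on partitioning the vertices of $Q_n$. The case where the blocks are boundaries of cubes was treated by Hammack and Kainen~\cite{HK}, using Keevash's theorem on the existence of designs~\cite{Keevash}. For $r \ge 2$ we too rely on an existence theorem for designs, but Theorem~\ref{thm:main} does not need it.

Section~\ref{sec:overview} reduces both theorems to three lemmas. In Section~\ref{sec:general} we prove a general result on partitions of product sets. Section~\ref{sec:convert} uses it to turn a weak kind of decomposition into a genuine one, and Section~\ref{sec:weak} constructs the weak decompositions. Section~\ref{sec:final} contains an application to vertex-transitive graphs and some questions.

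\section{Overview of the proof} \label{sec:overview}

\subsection{Product systems}

Our starting point is an idea of Gruslys, Leader and Tomon~\cite{GLTomon}, which has its origin in the work of Gruslys, Leader and Tan~\cite{GLTan}: suitable weighted covers of a set yield an exact partition of one of its powers.

Let $\F$ be a family of subsets of a finite set $S$. Given weights on the members of $\F$, the \emph{multiplicity} of a point is the sum of the weights of the members containing it. Non-negative integer weights form a \emph{$t$-partition} if all multiplicities equal $t$, and a \emph{$(1 \bmod t)$-partition} if they all lie in $\{1, 1+t, 1+2t, \dotsc\}$. A \emph{copy} of $A \subset S$ in $S^n$ is a product of $n$ sets, of which one is $A$ and the others are singletons.

\begin{thm}[Gruslys, Leader and Tomon~\cite{GLTomon}] \label{thm:glt}
If, for some positive integer $t$, the family $\F$ admits both a $t$-partition and a $(1 \bmod t)$-partition of $S$, then some power $S^n$ has a partition into copies of members of $\F$.
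\end{thm}

We will show that these covers exist automatically in the presence of a $p$-group of symmetries.

\begin{restatable}{thm}{pgroup} \label{thm:pgroup}
Let $p$ be a prime and let $P$ be a finite $p$-group acting transitively on a set $S$. Let $\F$ be a $P$-invariant family of subsets of $S$ such that the greatest common divisor of their sizes is a power of $p$. Then some power $S^n$ has a partition into copies of members of $\F$.
\end{restatable}

\subsection{Weak decompositions}

We fix $r$, $k$ and $\HH$. Write $E_I$ for the set of faces of type $I$ in $Q_V$; we identify it with $Q_{V \sm I}$. Each $E_I$ is a product set, but the set of all $r$-faces is not, and a block usually meets several of the sets $E_I$. So Theorem~\ref{thm:pgroup} can partition each $E_I$ separately, and the difficulty is to make these partitions fit together. We will do so by passing through two weaker notions of decomposition.

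A \emph{weighted $r$-graph} is a finitely supported integer-valued function $\lambda$ on the $r$-subsets of a set, usually $\N$. An \emph{$r$-graph} is the case where all values are $0$ or $1$. The \emph{degree} of a set $J$ is $\deg_\lambda(J) = \sum_{I \supset J} \lambda(I)$. We write $\gcd_s(\lambda)$ for the greatest common divisor of the degrees of the $s$-sets. For a family $\mathcal{L}$ of weighted $r$-graphs, $\gcd_s(\mathcal{L})$ is the greatest common divisor of the numbers $\gcd_s(\lambda)$ with $\lambda \in \mathcal{L}$. We say that
\begin{itemize}
 \item a weighted $r$-graph $\lambda$ is \emph{weakly decomposable} if it is supported on a finite set $V \subset \N$, and the blocks in $Q_V$ can be given integer weights, possibly negative, so that for all $I$ every face of type $I$ has multiplicity $\lambda(I)$;
 \item a non-negative weighted $r$-graph $\lambda$ on $[m]$, where $m \ge 2$, is \emph{resolvable} if there is a multiset $\B$ of blocks in $Q_m$ such that, for every $r$-set $I \subset [m]$, the non-empty sets $B \cap E_I$ with $B \in \B$, counted with multiplicity, can be arranged into $\lambda(I)$ partitions of $E_I$;
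 \item an $r$-graph $F$ on a finite set $V$ is \emph{decomposable} if the faces of $Q_V$ whose types are edges of $F$ can be partitioned into blocks.
\end{itemize}

Our goal is to show that the complete $r$-graph on $[n]$ is decomposable. The first lemma says that there are enough weak decompositions.

\begin{restatable}{lem}{weak} \label{lem:weak}
Let $\mathcal{W}$ be the family of weakly decomposable weighted $r$-graphs, and let $0 \le s < r$. Then $\gcd_s(\mathcal{W})$ divides $2^r h_s$, and it also divides an odd multiple of $g_s$.
\end{restatable}

The other two lemmas convert them into genuine decompositions, while keeping control of the degrees.

\begin{restatable}{lem}{resolve} \label{lem:resolve}
If $h_r$ is a power of $2$, then every weakly decomposable weighted $r$-graph is the difference of two resolvable ones.
\end{restatable}

\begin{restatable}{lem}{lift} \label{lem:lift}
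Let $\lambda$ be resolvable and let $q$ be a prime with $q \ge \max_I \lambda(I)$. Then there is a decomposable $r$-graph $F$ such that, for every $0 \le s < r$, the number $\gcd_s(F)$ is $\gcd_s(\lambda)$ times a power of $q$.
\end{restatable}

\subsection{Deducing the main theorems}

We use the following result, which is the case of a complete host in the theorem on designs with varying block sizes in~\cite[Section~1]{GKLO}.

\begin{thm}[Glock, K\"uhn, Lo and Osthus] \label{thm:gklo}
Let $\mathcal{K}$ be a finite non-empty family of non-empty $r$-graphs. If $n$ is sufficiently large and $\gcd_s(\mathcal{K})$ divides $\binom{n-s}{r-s}$ for all $0 \le s < r$, then the edges of the complete $r$-graph on $[n]$ can be partitioned into $r$-graphs isomorphic to members of $\mathcal{K}$.
\end{thm}

For $r = 1$ this is the elementary fact that every large multiple of the greatest common divisor of some positive integers is a sum of those integers, with repetitions allowed.

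\begin{proof}[Proof of Theorem~\ref{thm:faces} (assuming Lemmas~\ref{lem:weak}--\ref{lem:lift})]
A given $s$-face of $Q_n$ lies in $\binom{n-s}{r-s}$ of the $r$-faces, and the number of these in any block is a multiple of $g_s$. A given $s$-set lies in the types of $2^{n-r}\binom{n-s}{r-s}$ of the $r$-faces, and the number of these in any block is a multiple of $h_s$. So \eqref{eq:div} is necessary.

For the converse, the case $s = r$ of \eqref{eq:div} lets us assume that $h_r$ is a power of $2$. Let $\mathcal{D}$ be the family of non-empty decomposable $r$-graphs, and put $d_s = \gcd_s(\mathcal{D})$ for $0 \le s < r$. Lemma~\ref{lem:lift}, applied with two different primes, shows that $d_s$ divides $\gcd_s(\lambda)$ for every resolvable $\lambda$. By Lemma~\ref{lem:resolve}, $d_s$ divides $\gcd_s(\mathcal{W})$. Lemma~\ref{lem:weak} now shows that $d_s \neq 0$, that the odd part of $d_s$ divides $h_s$, and that the largest power of $2$ dividing $d_s$ divides $g_s$. Hence \eqref{eq:div} implies that $d_s$ divides $\binom{n-s}{r-s}$.

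Fix a finite family $\mathcal{K} \subset \mathcal{D}$ with $\gcd_s(\mathcal{K}) = d_s$ for all $s<r$. If $n$ is large and satisfies \eqref{eq:div}, then Theorem~\ref{thm:gklo} partitions the complete $r$-graph on $[n]$ into decomposable $r$-graphs. An $r$-graph that is decomposable on $V \subset [n]$ is also decomposable on $[n]$, since we can repeat its decomposition in every coset of $\FF_2^V$. Together these decompositions partition the $r$-faces of $Q_n$.
\end{proof}

Theorem~\ref{thm:main} follows at once. We have already seen that its conditions are necessary. For sufficiency, choose $k$ so large that the greatest common divisor defining $\dir(H)$ is attained by the copies of $H$ in $Q_k$, and let $\HH$ consist of the edge sets of these copies. Then $r = 1$, $g_0 = \gcd(H)$, $g_1 = 1$, $h_0 = e(H)$ and $h_1 = \dir(H)$.

\section{Product systems with a $p$-group of symmetries} \label{sec:general}

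This section is devoted to Theorem~\ref{thm:pgroup}.

\pgroup*

We first prove a statement about functions, which will be needed again in Section~\ref{sec:weak}.

\begin{prop} \label{prop:constant}
Let a finite $p$-group $P$ act transitively on $S$, and let $\psi : S \to \Z$ be a non-negative function that takes some value not divisible by $p$. Then there are positive integers $n$ and $\beta$, with $p \nmid \beta$, such that the constant function $\beta$ on $S^n$ is a sum of functions of the form
\begin{equation} \label{eq:elementary}
 x \mapsto \varphi(x)\,\psi(\gamma x_i),
\end{equation}
where $i \in [n]$, $\gamma \in P$ and $\varphi : S^n \to \Z$ does not depend on $x_i$.
\end{prop}

\begin{proof}
Consider the integer combinations of the functions $x \mapsto \psi(\gamma x)$ on $S$. Their reductions modulo $p$ form a non-zero vector space over $\FF_p$, on which $P$ acts linearly. The number of fixed vectors is divisible by $p$, so there is a non-zero fixed vector, and by transitivity it is constant. Therefore some integer combination $u$ of these functions can be written as $u = 1 - pf$ with $f : S \to \Z$.

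The function $\sum_{\gamma \in P} \psi(\gamma x)$ is a positive constant. Write it as $p^a \beta$ with $p \nmid \beta$, and put $n = a+1$. On $S^n$ we have the telescoping identity
$$
 1 = \sum_{i=1}^{a} u(x_i) \prod_{j < i} \big(p f(x_j)\big) + p^a \prod_{j=1}^{a} f(x_j).
$$
Multiply it by $\beta$, and in the last term replace $p^a\beta$ by $\sum_{\gamma} \psi(\gamma x_n)$. Every term on the right is now a sum of functions of the form \eqref{eq:elementary}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pgroup}]
Apply Proposition~\ref{prop:constant} to the indicator function of a non-empty set $A_0 \in \F$, obtaining $n$ and $\beta$. Let $\F'$ be the family of all copies of members of $\F$ in $S^n$. Each function \eqref{eq:elementary} is an integer combination of indicator functions of members of $\F'$, and hence so is the constant $\beta$.

For $A \in \F$, the sets $\gamma A \times \{y\}$ with $\gamma \in P$ and $y \in S^{n-1}$ cover every point exactly $t_A = |A||P|/|S|$ times. The greatest common divisor of the numbers $t_A$ is a power of $p$, so it is coprime to $\beta$. It follows that there are integer weights on $\F'$ for which every point has multiplicity $1$.

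Put $t = t_{A_0}$. We have just seen that $\F'$ admits a $t$-partition of $S^n$. If we replace each of the above integer weights by the element of $[t]$ congruent to it modulo $t$, we obtain a $(1 \bmod t)$-partition. By Theorem~\ref{thm:glt}, some power of $S^n$ has a partition into copies of members of $\F'$, and these are copies of members of $\F$.
\end{proof}

\section{From weak decompositions to decompositions} \label{sec:convert}

\subsection{Proof of Lemma~\ref{lem:resolve}}

\resolve*

We assume throughout this subsection that $h_r$ is a power of $2$. A \emph{label} is a pair $\alpha = (H, I_0)$, with $H \in \HH$ and $I_0$ an $r$-subset of $[k]$, such that the set $T_\alpha = H \cap E_{I_0}$ is non-empty. We view $T_\alpha$ as a subset of the $(k-r)$-dimensional cube $Q_{[k] \sm I_0}$. Its images under embeddings are called \emph{$\alpha$-tiles}. A \emph{tile} is an $\alpha$-tile for some $\alpha$, and a \emph{tiling} of a cube is a partition of its vertices into tiles.

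An embedding $Q_k \to Q_m$ with $\pi(I_0) = I$ induces an embedding $Q_{[k] \sm I_0} \to Q_{[m] \sm I}$, and every embedding of the latter kind arises exactly $r!\,2^r$ times. In particular, the non-empty sets $B \cap E_I$, where $B$ is a block, are exactly the tiles in $E_I$.

The family of tiles in $Q_{k-r}$ is invariant under translations, and the greatest common divisor of their sizes is $h_r$. By Theorem~\ref{thm:pgroup}, there is an integer $\ell$ such that $Q_\ell$ has a tiling. Then so does every cube of dimension at least $\ell$.

We first build a resolvable multiset of blocks that is rich enough to absorb negative weights.

\begin{prop} \label{prop:uniform}
For every sufficiently large $m$ there are an integer $\Lambda$ and a multiset $\U$ of blocks in $Q_m$, containing every block, with the following property. For each $r$-set $I \subset [m]$, the non-empty sets $B \cap E_I$ with $B \in \U$ can be arranged into $\Lambda$ tilings of $E_I$, among which every tiling of $E_I$ appears.
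\end{prop}

\begin{proof}
A \emph{labelled tiling} is a tiling of $Q_{m-r}$ in which each tile is given a label $\alpha$ for which it is an $\alpha$-tile. For a labelled tiling $\tau$, let $c(\tau)_\alpha$ be the number of tiles labelled $\alpha$, and let $\omega(\tau)_\alpha = 2^{r-m} |T_\alpha|\, c(\tau)_\alpha$ be the proportion of the cube that they cover.

Fix $\varepsilon > 0$. We claim that if $m$ is large, then for each $\alpha$ there is a labelled tiling $\tau_\alpha$ with $\omega(\tau_\alpha)_\alpha \ge 1 - \varepsilon$. Choose $j$ with $(1 - 2^{r-k})^j \le \varepsilon$ and write $Q_{m-r} = (Q_{k-r})^j \times Q_{\ell'}$, where $\ell' \ge \ell$. For $i \le j$, the points whose $i$-th component is the first to lie in $T_\alpha$ form a disjoint union of $\alpha$-tiles. The remaining points make up a proportion at most $\varepsilon$ of the cube. They form a disjoint union of cubes of dimension $\ell'$, so they can be tiled too. This proves the claim.

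Each vector $\omega(\tau_\alpha)$ is within $\varepsilon$, in every coordinate, of the corresponding standard basis vector. So if $\varepsilon$ is small enough in terms of $\HH$, these vectors form a basis in which $(|T_\alpha|)_\alpha$ has positive coefficients. After rescaling the coordinates, this says that the $c(\tau_\alpha)$ form a basis in which $\mathbf{1} = (1, \dotsc, 1)$ has positive coefficients. For a large integer $N$, the vector $N\mathbf{1} - \sum_\tau c(\tau)$, where the sum is over all labelled tilings, therefore has positive rational coefficients in this basis.

Clearing denominators, we obtain a multiset of labelled tilings that contains every labelled tiling and uses all labels equally often. Replace each of its members by its images under all automorphisms of $Q_{m-r}$, and call the resulting multiset $\mathcal{T}$. In $\mathcal{T}$ every label $\alpha$ is used the same number $N_1$ of times. These uses are spread evenly over the $\alpha$-tiles, because the automorphism group is transitive on $\alpha$-tiles.

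Now let $\U_0$ contain one block $B = \iota(H)$ for every $H \in \HH$ and every embedding $\iota : Q_k \to Q_m$. Fix $I$. If $B \cap E_I$ is non-empty, give it the label $(H, \pi^{-1}(I))$, where $\pi$ is the injection belonging to $\iota$. By the remark on induced embeddings, every label $\alpha$ is used $N_2$ times, where $N_2$ depends on neither $\alpha$ nor $I$, and these uses are again spread evenly over the $\alpha$-tiles. Hence $N_1$ repetitions of $\U_0$ produce the same multiset of tiles in $E_I$ as $N_2$ repetitions of $\mathcal{T}$. We take $\U = N_1 \U_0$ and $\Lambda = N_2 |\mathcal{T}|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resolve}]
Let $w$ be a weight function on the blocks in $Q_V$ which shows that $\lambda$ is weakly decomposable. Take $m \ge 2$ so large that Proposition~\ref{prop:uniform} applies, that $V \subset [m]$, and that $W = [m] \sm V$ has at least $\ell$ elements. Fix a tiling $\tau$ of $Q_W$.

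We work with formal integer combinations of blocks and of tiles, and we identify a tiling with the sum of its tiles. Let $\partial_I$ be the linear map that sends a block $B$ in $Q_m$ to the tile $B \cap E_I$, or to $0$ if this set is empty. In $Q_m = Q_V \times Q_W$ we define
$$
 \widetilde{w} = \sum_{B} \sum_{y \in Q_W} w(B)\, \big(B \times \{y\}\big).
$$
We claim that $\partial_I \widetilde{w}$ is an integer combination of tilings of $E_I$ whose coefficients sum to $\lambda(I)$.

If $I \not\subset V$, then $\partial_I \widetilde{w} = 0$ and $\lambda(I) = 0$. Suppose that $I \subset V$, and put $S = Q_{V \sm I}$, so that $E_I = S \times Q_W$. For a tile $A \subset S$, let $\zeta(A)$ be the total weight of the blocks in $Q_V$ whose set of faces of type $I$ is $A$. Then $\sum_{A \ni x} \zeta(A) = \lambda(I)$ for all $x \in S$. Whenever $A$ is a tile in $S$ or is empty, we have a tiling
$$
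 \tau^A = \sum_{y \in Q_W} \big(A \times \{y\}\big) + \sum_{x \in S \sm A} \, \sum_{T \in \tau} \big(\{x\} \times T\big)
$$
of $E_I$. With $A$ ranging over the tiles in $S$,
$$
 \partial_I \widetilde{w} = \sum_{A} \zeta(A)\, \tau^A + \Big( \lambda(I) - \sum_A \zeta(A) \Big) \tau^{\es}.
$$
Indeed, the terms $A \times \{y\}$ on the right add up to $\partial_I \widetilde{w}$, while the terms $\{x\} \times T$, for given $x$ and $T$, have total coefficient $\lambda(I) - \sum_{A \ni x} \zeta(A) = 0$. The claim follows.

Let $\U$ and $\Lambda$ be given by Proposition~\ref{prop:uniform}, and let $N$ be large. Since $\U$ contains every block, $N\U + \widetilde{w}$ is a multiset of blocks. Since every tiling of $E_I$ appears in the arrangement of $\partial_I \U$, the claim shows that $\partial_I (N\U + \widetilde{w})$ is a non-negative integer combination of tilings, with coefficients summing to $N\Lambda + \lambda(I)$. So the weighted $r$-graph $N\Lambda + \lambda$ on $[m]$ is resolvable. The constant weighted $r$-graph $N\Lambda$ on $[m]$ is also resolvable, by means of $N\U$, and their difference is $\lambda$.
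\end{proof}

\subsection{Proof of Lemma~\ref{lem:lift}}

\lift*

We will replace each coordinate of $Q_m$ by a group of coordinates, and map the large cube to the small one by adding up the coordinates in each group; this device is familiar from the construction of perfect codes. Each type $I$ then splits into many types, and different ones can carry different partitions of $E_I$. The next proposition lets us share out the types consistently. It is a variant of the construction of transversal designs from Reed--Solomon codes; a related construction with Cauchy matrices appears in~\cite{GKLO}.

\begin{prop} \label{prop:algebra}
Let $m \ge \max\{r, 2\}$ and let $q$ be a prime. There are a finite extension $K$ of $\FF_q$ and $\FF_q$-linear maps $\Phi_I : K^I \to \FF_q$, one for each $r$-set $I \subset [m]$, such that
\begin{enumerate}[(a)]
 \item $\Phi_I$ is non-zero on each of the $r$ factors of $K^I$;
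 \item for every choice of elements $\gamma_I \in \FF_q$ there is a set $Y \subset K^m$ such that, for every $I$, the projection $K^m \to K^I$ maps $Y$ bijectively onto $\Phi_I^{-1}(\gamma_I)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K = \FF_q(\theta)$ have degree $m^m$ over $\FF_q$, and put $a_j = \theta^{m^{j-1}}$ for $j \in [m]$. The monomials in $a_1, \dotsc, a_m$ with all exponents less than $m$ are exactly $1, \theta, \dotsc, \theta^{m^m - 1}$, so they are linearly independent over $\FF_q$. In particular the $a_j$ are distinct. With $\Tr : K \to \FF_q$ denoting the trace, we define
$$
 \Phi_I(v) = \Tr \Bigg( \sum_{i \in I} \frac{v_i}{\prod_{j \in I \sm \{i\}} (a_i - a_j)} \Bigg).
$$
For $b \neq 0$ the map $v \mapsto \Tr(bv)$ on $K$ is non-zero, which gives (a).

We next check that the $\Phi_I$, viewed as maps on $K^m$, are linearly independent. Suppose that $\sum_I \mu_I \Phi_I = 0$ with $\mu_I \in \FF_q$, and fix $i \in [m]$. Restricting to the $i$-th factor, we see that $\sum_{I \ni i} \mu_I \prod_{j \in I \sm \{i\}} (a_i - a_j)^{-1} = 0$. Therefore the polynomial
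$$
 \sum_{I \ni i} \mu_I \prod_{j \in [m] \sm I} (X_i - X_j)
$$
vanishes at $(a_1, \dotsc, a_m)$. Its degree is less than $m$, so it is the zero polynomial. Setting $X_i = 0$ gives $\mu_I = 0$ for all $I$ containing $i$. As $i$ was arbitrary, all the $\mu_I$ vanish.

Hence, given the $\gamma_I$, there is $v^0 \in K^m$ with $\Phi_I(v^0) = \gamma_I$ for all $I$. Let $Y$ consist of the points $v^0 + (f(a_1), \dotsc, f(a_m))$, where $f \in K[X]$ has degree less than $r$ and its coefficient of $X^{r-1}$ has trace $0$. By Lagrange interpolation, $f \mapsto (f(a_i))_{i \in I}$ is a bijection from the polynomials of degree less than $r$ to $K^I$, and the value of $\Phi_I$ at $(f(a_i))_{i \in I}$ is the trace of the coefficient of $X^{r-1}$ in $f$. This gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lift}]
Let $\B$ be a multiset of blocks in $Q_m$ which shows that $\lambda$ is resolvable; we treat repeated members as distinct. For each $I$, index the $\lambda(I)$ partitions of $E_I$ by the elements of a set $\Gamma_I \subset \FF_q$ of size $\lambda(I)$. For $B \in \B$, let $\gamma_I(B)$ be the index of the partition to which $B \cap E_I$ was assigned; if $B \cap E_I$ is empty, put $\gamma_I(B) = 0$. Take $K$ and $\Phi_I$ from Proposition~\ref{prop:algebra}, and let $Y_B$ be the set given by part (b) for the elements $\gamma_I(B)$.

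Put $V = [m] \times K$. For $I \subset [m]$ and $v \in K^I$, write $\bar{v} = \{(i, v_i) : i \in I\} \subset V$. We define an $r$-graph on $V$ by
$$
 F = \big\{ \bar{v} \,:\, I \subset [m],\ |I| = r,\ v \in K^I,\ \Phi_I(v) \in \Gamma_I \big\}.
$$
Let $s < r$. By (a), if $|J| = s$ and $v \in K^J$, then $\bar{v}$ has degree $q^{-1}|K|^{r-s} \deg_\lambda(J)$ in $F$. All other $s$-subsets of $V$ have degree $0$. So $\gcd_s(F)$ is as required, and it remains to show that $F$ is decomposable.

Define $\rho : Q_V \to Q_m$ by $\rho(x)_i = \sum_{b \in K} x_{(i,b)}$. For $B \in \B$ and $y \in K^m$, let $B^y$ be the set of $r$-faces $\sigma$ of $Q_V$ whose type is contained in $\bar{y}$ and which satisfy $\rho(\sigma) \in B$. On each coset of $\FF_2^{\bar{y}}$, the map $\rho$ is a bijection onto $Q_m$ whose inverse is an embedding. So $B^y$ is a disjoint union of blocks, one in each coset.

We show that the sets $B^y$ with $B \in \B$ and $y \in Y_B$ partition the faces whose types are edges of $F$. Every face in one of these sets has type $\bar{v}$ for some $r$-set $I$ and some $v \in K^I$. Let $\sigma$ be any face of such a type, so that $\rho(\sigma) \in E_I$. Then $\sigma \in B^y$ if and only if $\rho(\sigma) \in B$ and $y$ projects to $v$. By (b), there is exactly one $y \in Y_B$ projecting to $v$ if $\gamma_I(B) = \Phi_I(v)$, and none otherwise. So the number of times that $\sigma$ is covered is
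$$
 \big| \{ B \in \B : \rho(\sigma) \in B \text{ and } \gamma_I(B) = \Phi_I(v) \} \big|.
$$
If $\Phi_I(v) \notin \Gamma_I$, this number is $0$. If $\Phi_I(v) \in \Gamma_I$, it is $1$, because $\rho(\sigma)$ lies in exactly one part of the partition with index $\Phi_I(v)$.
\end{proof}

\section{Constructing weak decompositions} \label{sec:weak}

It remains to prove Lemma~\ref{lem:weak}.

\weak*

The first assertion will follow by summing over translates. That loses powers of $2$, and the work lies in recovering them. For $H \in \HH$ and $v \in Q_k$, the \emph{link} of $H$ at $v$ is the $r$-graph on $[k]$ formed by the types of the faces of $H$ that contain $v$. We write $\psi_{H,J}(v)$ for the degree of $J$ in this link. This is the number of faces of $H$ that contain the face of type $J$ through $v$, so
\begin{equation} \label{eq:links}
 g_s = \gcd \big\{ \psi_{H,J}(v) : H \in \HH,\ J \subset [k],\ |J| = s,\ v \in Q_k \big\}.
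\end{equation}
We will show that every link has a weakly decomposable odd multiple.

\subsection{Separating positions from directions}

In this section, a \emph{function} is a map on $\FF_2^{\N}$ that depends on only finitely many of the coordinates $x_1, x_2, \dotsc$; it takes integer values unless we say otherwise. Let $z_1, z_2, \dotsc$ be commuting indeterminates and write $z^I = \prod_{i \in I} z_i$. A \emph{form} is a finite sum $w = \sum_I w_I z^I$ over $r$-sets $I \subset \N$, where the $w_I$ are functions.

A block $B$ in $Q_V$, where $V \subset \N$, gives a form: the coefficient of $z^I$ is $1$ at $x$ if $B$ has a face of type $I$ containing $x|_V$, and is $0$ otherwise. Let $L$ be the additive group generated by these forms. If $V \subset V'$, then the form of $B$ is the sum of the forms of the blocks $B \times \{y\}$ with $y \in Q_{V' \sm V}$. So each element of $L$ comes from weights on the blocks of a single cube, and therefore
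\begin{equation} \label{eq:criterion}
 \text{if } \sum_I \lambda(I) z^I \in L, \text{ then $\lambda$ is weakly decomposable.}
\end{equation}

We write a face of $Q_k$ as a word $\sigma \in \{0, 1, *\}^k$, with stars in the positions that belong to its type. For an $\FF_2$-valued function $\xi$ and $d \in \N$, we let $[\xi, d]_0$ and $[\xi, d]_1$ be the indicator functions of $\xi = 0$ and $\xi = 1$, and we put $[\xi, d]_* = z_d$. Given $H \in \HH$, a $k$-tuple $\xi$ of such functions and a $k$-tuple $d$ of distinct indices, we define the form
$$
 H(\xi; d) = \sum_{\sigma \in H} \prod_{j=1}^k [\xi_j, d_j]_{\sigma_j}.
$$
For a $k$-tuple $c$ of indices we abbreviate $(x_{c_1}, \dotsc, x_{c_k})$ to $x_c$. Thus $H(x_c + y; c)$, for $y \in Q_k$, is the form of a block in $Q_{\{c_1, \dotsc, c_k\}}$. Here the same coordinates determine both the positions and the directions of the faces. With signed weights, the two roles can be separated.

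\begin{prop} \label{prop:separate}
Let $c_1, \dotsc, c_k, d_1, \dotsc, d_k$ be distinct indices, and let $\varphi$ be a function that depends on none of these coordinates. Then $\varphi \cdot H(x_c + y; d) \in L$ for all $H \in \HH$ and $y \in Q_k$.
\end{prop}

\begin{proof}
Suppose first that $b$ is a $k$-tuple of distinct indices, and that $\varphi$ and the $\FF_2$-valued functions $\eta_1, \dotsc, \eta_k$ do not depend on $x_b$. Then
\begin{equation} \label{eq:shift}
 \varphi \cdot H(x_b + \eta; b) \in L.
\end{equation}
Indeed, let $V$ be a finite set containing all the coordinates involved. On each coset of $\FF_2^{\{b_1, \dotsc, b_k\}}$ in $Q_V$ the functions $\varphi$ and $\eta_j$ are constant, so our form is a sum, over these cosets, of integer multiples of forms of blocks.

Now, for every $j$ and every symbol $\epsilon \in \{0, 1, *\}$, we have
$$
 [x_{c_j} + y_j, d_j]_\epsilon = [x_{c_j} + y_j, c_j]_\epsilon - [x_{c_j} + x_{d_j}, c_j]_\epsilon + [x_{c_j} + x_{d_j}, d_j]_\epsilon,
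$$
since on the right the first two terms cancel if $\epsilon = *$, and the last two cancel otherwise. Substitute this into the definition of $H(x_c + y; d)$ and expand the products. This expresses $\varphi \cdot H(x_c + y; d)$ as a signed sum of $3^k$ forms $\varphi \cdot H(x_b + \eta; b)$. In each of them $b_j$ is one of $c_j$ and $d_j$, while $\eta_j$ is either a constant or the coordinate indexed by the other one. So each of them lies in $L$, by \eqref{eq:shift}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:weak}}

We now reserve odd indices for positions and even indices for directions. A form is \emph{split} if its coefficients depend only on coordinates with odd indices, and it involves $z_i$ only for even $i$. Let $M$ be the group generated by the forms $\varphi \cdot H(x_c + y; d)$ of Proposition~\ref{prop:separate} in which the $c_j$ are odd, the $d_j$ are even and $\varphi$ depends only on coordinates with odd indices. Then $M \subset L$, the members of $M$ are split, and $M$ is invariant under permutations of $z_2, z_4, \dotsc$.

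The \emph{degree} of a set $J$ in a form $w$ is the function $\deg_w(J) = \sum_{I \supset J} w_I$. It is convenient to put
$$
 D_s w = \sum_{|J| = s} \deg_w(J)\, z^J.
$$
We call $w$ \emph{divisible} if, for all $0 \le s \le r$, the degrees of $s$-sets take only values divisible by $g_s$. In the form $\varphi \cdot H(x_c + y; d)$, the set $\{d_j : j \in J_0\}$ has degree $\varphi \cdot \psi_{H,J_0}(x_c + y)$, and sets not contained in $\{d_1, \dotsc, d_k\}$ have degree $0$. So every member of $M$ is divisible.

We will prove a converse, up to odd factors, by correcting the degrees of $s$-sets for $s = 0, \dotsc, r$ in turn. This is the scheme by which Graver and Jurkat~\cite{GJ} and Wilson~\cite{Wilson1973} constructed integral designs, and we use the following result of theirs. An \emph{$s$-octahedron} is a polynomial $\prod_{i=1}^s (z_{a_i} - z_{b_i})$ in which the $2s$ indices are distinct; for $s = 0$ it is the constant $1$.

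\begin{thm}[Graver and Jurkat; Wilson] \label{thm:octahedra}
Let $\mu$ be a weighted $s$-graph on an infinite set $U \subset \N$, in which every set of size less than $s$ has degree $0$. Then $\sum_J \mu(J) z^J$ is an integer combination of $s$-octahedra with indices in $U$.
\end{thm}

For $s \le 1$, which is all that Theorem~\ref{thm:main} requires, this is trivial.

\begin{prop} \label{prop:octahedron}
Let $0 \le s \le r$, let $O$ be an $s$-octahedron with even indices, and let $f$ be a function of the coordinates with odd indices. Then there are $u \in M$ and an odd integer $\beta$ such that $D_s u = \beta g_s f O$, and $D_{s'} u = 0$ for all $s' < s$.
\end{prop}

\begin{proof}
Write $O = \prod_{i=1}^s (z_{a_i} - z_{b_i})$ and $A = \{a_1, \dotsc, a_s\}$. By \eqref{eq:links}, there are $H \in \HH$ and an $s$-set $J_0 \subset [k]$ such that the integer-valued map $\psi = \psi_{H,J_0}/g_s$ takes an odd value. Fix a $k$-tuple $d$ of distinct even indices that avoids $b_1, \dotsc, b_s$ and satisfies $\{d_j : j \in J_0\} = A$.

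Apply Proposition~\ref{prop:constant} to $\psi$, with $S = Q_k$ acting on itself by translations. We realise the $n$ factors of $S^n$ as disjoint $k$-tuples of coordinates with odd indices, on none of which $f$ depends. This expresses an odd constant $\beta$ as a sum of terms $\varphi \cdot \psi(x_c + y)$, where $c$ is one of these tuples and $\varphi$ depends only on the others. Let $u_0$ be the sum of the corresponding forms $f \varphi \cdot H(x_c + y; d)$. Then $u_0 \in M$ and $\deg_{u_0}(A) = \beta g_s f$, and $u_0$ involves none of the $z_{b_i}$.

Let $\pi_i$ exchange $z_{a_i}$ and $z_{b_i}$, and put $u = (1 - \pi_1) \dotsm (1 - \pi_s) u_0 \in M$. The $\pi_i$ commute, so if a set $J$ contains neither $a_i$ nor $b_i$ for some $i$, then $\deg_u(J) = 0$. This covers all sets of size less than $s$, and all $s$-sets except those with exactly one element in each pair $\{a_i, b_i\}$. Let $J$ be such an $s$-set, containing $j$ of the $b_i$. In the expansion of $u$, the only term that can contribute to $\deg_u(J)$ is the one that applies exactly those $\pi_i$ for which $b_i \in J$. Hence $\deg_u(J) = (-1)^j \beta g_s f$, as required.
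\end{proof}

\begin{prop} \label{prop:divisible}
Every divisible split form has an odd multiple in $M$.
\end{prop}

\begin{proof}
We use downward induction on $s$, from $r+1$ to $0$, to prove the statement for those divisible split forms $w$ that satisfy $D_{s'} w = 0$ for all $s' < s$. The case $s = 0$ is the proposition. If $s = r+1$, then $w = D_r w = 0$.

Let $s \le r$. For each $x$, the formula $\mu_x(J) = \deg_w(J)(x)/g_s$ defines a weighted $s$-graph on the even positive integers. If $|J'| = s' < s$, then
$$
 g_s \deg_{\mu_x}(J') = \binom{r - s'}{s - s'} \deg_w(J')(x) = 0,
$$
so Theorem~\ref{thm:octahedra} applies to $\mu_x$. Moreover, $\mu_x$ is determined by finitely many coordinates of $x$, all with odd indices. We can therefore write $D_s w = g_s \sum_i f_i O_i$, where the sum is finite, the $O_i$ are $s$-octahedra with even indices, and the $f_i$ are functions of coordinates with odd indices.

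Apply Proposition~\ref{prop:octahedron} to each term, and pass to a common odd multiple of the resulting odd integers. We obtain $u \in M$ and an odd $\beta$ such that $D_{s'}(\beta w - u) = 0$ for all $s' \le s$. The form $\beta w - u$ is split and divisible, so by induction it has an odd multiple in $M$. Then so does $w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weak}]
Let $H \in \HH$. Its $2^k$ translates in $Q_k$ cover every face of type $I$ exactly $2^r |H \cap E_I|$ times. So the weighted $r$-graph $I \mapsto 2^r |H \cap E_I|$ lies in $\mathcal{W}$. As $H$ varies, the degrees of $s$-sets in these weighted $r$-graphs have greatest common divisor $2^r h_s$. This proves the first assertion.

Now let $\lambda$ be the link of some $H \in \HH$ at some vertex, with each $j \in [k]$ renamed $2j$. The form $\sum_I \lambda(I) z^I$ is split, and it is divisible by \eqref{eq:links}. By Proposition~\ref{prop:divisible} it has an odd multiple in $M \subset L$, so by \eqref{eq:criterion} an odd multiple of $\lambda$ lies in $\mathcal{W}$. There are finitely many links, so one odd multiplier $\beta$ serves for all of them. By \eqref{eq:links}, $\gcd_s(\mathcal{W})$ divides $\beta g_s$.
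\end{proof}

\section{Concluding remarks and open problems} \label{sec:final}

Theorem~\ref{thm:pgroup} also has a consequence for vertex partitions. Gruslys~\cite{Gruslys} conjectured that if $G$ is a finite vertex-transitive graph, $H$ is an induced subgraph of $G$ and every prime factor of $|H|$ divides $|G|$, then the vertices of some Cartesian power $G^n$ can be partitioned into induced copies of $H$. He proved this for hypercubes. Bonamy, Morrison and Scott~\cite{BMS} proved it for the tori $C_k^m$ with $k$ even, and found counterexamples for every odd $k$ that is not a prime power. The remaining tori, with $k$ an odd prime power, are covered by the following.

\begin{cor}
Let $G$ be a vertex-transitive graph whose order is a power of a prime $p$, and let $H$ be an induced subgraph of $G$ whose order is a power of $p$. Then, for all sufficiently large $n$, the vertices of $G^n$ can be partitioned into induced copies of $H$.
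\end{cor}

\begin{proof}
Let $P$ be a Sylow $p$-subgroup of $\Gamma = \operatorname{Aut}(G)$, and let $\Gamma_v$ be the stabiliser of a vertex $v$. The $P$-orbit of $v$ has size $|P|/|P \cap \Gamma_v|$. This is at least the largest power of $p$ dividing $|\Gamma|/|\Gamma_v| = |G|$, so $P$ is transitive. Theorem~\ref{thm:pgroup}, applied to the images of $V(H)$ under $P$, gives the partition for one value of $n$, and hence for all larger values.
\end{proof}

Our proof of Theorem~\ref{thm:main} needs $n$ to be very large, mainly because Proposition~\ref{prop:uniform} uses every tiling of a large cube. The results for trees and paths suggest that the truth may be much smaller.

\begin{qn}
Is there an absolute constant $C$ such that the conclusion of Theorem~\ref{thm:main} holds for all $n \ge |H|^C$?
\end{qn}

If $\dir(H)$ is not a power of $2$, then any family of edge-disjoint copies of $H$ in $Q_n$ misses an edge in every direction, so at least $n$ edges are uncovered. Offner's theorem~\cite{Offner} gives a family that misses $o(n2^n)$ edges.

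\begin{qn}
Let $H$ be a subgraph of a hypercube. Is there a constant $c = c(H)$ such that, for all large $n$, edge-disjoint copies of $H$ can cover all but at most $n^c$ edges of $Q_n$?
\end{qn}

\begin{thebibliography}{99}

\bibitem{AR} D.~Anick and M.~Ramras, \emph{Edge decompositions of hypercubes by paths}, Australas. J. Combin. \textbf{61} (2015), 210--226.

\bibitem{AOT} M.~Axenovich, D.~Offner and C.~Tompkins, \emph{Long path and cycle decompositions of even hypercubes}, European J. Combin. \textbf{95} (2021), 103320.

\bibitem{BHLMT} J.~Bensmail, A.~Harutyunyan, T.-N.~Le, M.~Merker and S.~Thomass\'e, \emph{A proof of the Bar\'at--Thomassen conjecture}, J. Combin. Theory Ser. B \textbf{124} (2017), 39--55.

\bibitem{BMS} M.~Bonamy, N.~Morrison and A.~Scott, \emph{Partitioning the vertices of a torus into isomorphic subgraphs}, J. Combin. Theory Ser. A \textbf{174} (2020), 105252.

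\bibitem{Erde} J.~Erde, \emph{Decomposing the cube into paths}, Discrete Math. \textbf{336} (2014), 41--45.

\bibitem{Fink} J.~F.~Fink, \emph{On the decomposition of $n$-cubes into isomorphic trees}, J. Graph Theory \textbf{14} (1990), 405--411.

\bibitem{GKLO} S.~Glock, D.~K\"uhn, A.~Lo and D.~Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. \textbf{284} (2023), no.~1406; arXiv:1611.06827.

\bibitem{GJ} J.~E.~Graver and W.~B.~Jurkat, \emph{The module structure of integral designs}, J. Combin. Theory Ser. A \textbf{15} (1973), 75--90.

\bibitem{Gruslys} V.~Gruslys, \emph{Decomposing the vertex set of a hypercube into isomorphic subgraphs}, arXiv:1611.02021.

\bibitem{GLTan} V.~Gruslys, I.~Leader and T.~S.~Tan, \emph{Tiling with arbitrary tiles}, Proc. Lond. Math. Soc. \textbf{112} (2016), 1019--1039.

\bibitem{GLTomon} V.~Gruslys, I.~Leader and I.~Tomon, \emph{Partitioning the Boolean lattice into copies of a poset}, J. Combin. Theory Ser. A \textbf{161} (2019), 81--98.

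\bibitem{HK} R.~H.~Hammack and P.~C.~Kainen, \emph{Factorization of Platonic polytopes into canonical spheres}, arXiv:2108.07867.

\bibitem{HSW} P.~Horak, J.~\v{S}ir\'a\v{n} and W.~Wallis, \emph{Decomposing cubes}, J. Austral. Math. Soc. Ser. A \textbf{61} (1996), 119--128.

\bibitem{Keevash} P.~Keevash, \emph{The existence of designs}, arXiv:1401.3665.

\bibitem{Offner} D.~Offner, \emph{Packing the hypercube}, Discuss. Math. Graph Theory \textbf{34} (2014), 85--93.

\bibitem{Wilson1973} R.~M.~Wilson, \emph{The necessary conditions for $t$-designs are sufficient for something}, Utilitas Math. \textbf{4} (1973), 207--215.

\bibitem{Wilson1976} R.~M.~Wilson, \emph{Decompositions of complete graphs into subgraphs isomorphic to a given graph}, Congr. Numer. \textbf{15} (1976), 647--659.

\end{thebibliography}

\end{document}
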